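\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CV}{\mathbb{A}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\oC}{\overline{C}}
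\newcommand{\kos}{/\!\!/}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\title[Vanishing beyond slope one]{The rational homology of $\Aut(F_n)$ vanishes beyond slope one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hatcher--Vogtmann used their degree theorem to show that the rational homology of $\Aut(F_n)$ stabilizes with slope $4/5$. We show that it stabilizes with slope strictly greater than $1$: the groups $H_d(\Aut(F_n);\Q)$ and $H_d(\Out(F_n);\Q)$ vanish for $0<d\le \frac{31}{30}n-\frac32$. No vanishing line of slope greater than $1$ exists with coefficients twisted by the determinant.
\end{abstract}
\maketitle

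\section{Introduction}

The group $\Aut(F_n)$ acts with finite stabilizers on \emph{Auter Space} $\CV_n$, a contractible space of based marked metric graphs of rank $n$ \cite{CulV,Cerf}. The \emph{degree} of such a graph is $2n$ minus the valence of its basepoint. Write $\CV_n^{\le d}$ for the subspace of graphs of degree at most $d$.

\begin{theorem}[Hatcher--Vogtmann \cite{Cerf}]\label{degree}
The space $\CV_n^{\le d}$ is $(d-1)$-connected.
\end{theorem}

The purpose of this theorem was homological stability. Hatcher--Vogtmann \cite{HVrat} deduced that $H_d(\Aut(F_n);\Q)$ is independent of $n$ for $n\ge 5(d+1)/4$, and Galatius \cite{Gal} proved that the stable groups vanish for $d>0$. This gives vanishing for $0<d\le\frac45n-1$, which is still the range recorded in the recent work of Grego--V\'itek--Willwacher \cite{GVW}. Bridson--Vogtmann \cite[Question 29]{BV} asked where the rational homology really stabilizes.

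There is a natural barrier at slope one. The first non-trivial class lies in $H_4(\Aut(F_4);\Q)$ \cite{HVrat}. More seriously, Kupers--Miller--Patzt \cite{KMP} showed that $H_{n-1}(\Out(F_n);\Q^{\det})\neq0$ for all even $n\ge4$. An argument that is insensitive to twisting by the determinant therefore cannot give a slope greater than $1$. With $\mathbb F_2$-coefficients, the optimal slope is only $2/3$ \cite{Wang}. Our main result is that the untwisted rational homology passes this barrier.

\begin{theorem}\label{main}
If $0<d\le \frac{31}{30}n-\frac32$, then $H_d(\Aut(F_n);\Q)=0$ and $H_d(\Out(F_n);\Q)=0$.
\end{theorem}

In particular, each diagonal $d=n+c$ with $c\geq 0$ carries only finitely many non-zero groups, and none with $n\ge30c+45$.

The proof uses the degree theorem in a different way from \cite{HVrat}. Let $L$ be the free Lie algebra on a symplectic vector space and let $\fh$ be Kontsevich's Lie algebra of positive symplectic derivations of $L$. We read Theorem \ref{degree} as an acyclicity statement for the $\fh$-modules $L^{\otimes p}$. We then show that the homology of all the groups $\Aut(F_n)$ is exactly the difference between the invariant cohomology of $\fh$ and that of its quotient $\fd$, the positive derivations of the Lie algebra of a closed surface. The kernel of $\fh\to\fd$ thus gives a new system of generators for a complex computing this homology. One generator accounts for stabilization. One family of generators lies on the line of slope one, and all the others lie above it. We show that the critical family satisfies Pl\"ucker relations. These reduce the problem to the nilpotence of a single class, the first Morita class, whose square we show to be zero.

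Several ingredients come from elsewhere. The passage between graphs and $\fh$ is due to Kontsevich \cite{Kon} and Conant--Vogtmann \cite{CV}. Graded versions of $\fh$ and $\fd$ appear in work of Berglund--Madsen \cite{BM}, and Felder--Naef--Willwacher \cite{FNW} compare the closed and bounded cases for commutative graph complexes. Raising a vanishing line by controlling a few classes on it is a strategy of Galatius--Kupers--Randal-Williams \cite{GKRW}.

\begin{remark}
Aygun--Miller \cite{AM} extended the degree theorem to the simplicial closure of Auter Space, and noted that they knew of no application of their extension to homological stability. We use their device of sorting graphs by \emph{pillars} in Lemma \ref{acyclic}, but the only connectivity result we need is Theorem \ref{degree}. We do not determine the exact stable range, and we do not expect $31/30$ to be optimal. The Morita classes are non-zero \cite{KMP}, so the optimal slope is at most $2$.
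\end{remark}

\section{Background}

This section fixes notation for derivations and graph complexes and collects the results that we quote.

\subsection{Derivations and graph complexes}

\begin{convention}
We work over $\Q$. Vector spaces are graded by \emph{weight} and are finite-dimensional in each weight. They may also have a degree, which alone governs signs. We write $\Sym$ for the free graded-commutative algebra and $S^k$ for its homogeneous parts. Duals are graded duals, and the dual of a space of weight $w$ has weight $w$. We fix a symplectic vector space $V$ of weight $1$. All statements are to be read one weight at a time, with $\dim V$ large compared with that weight.
\end{convention}

\begin{definition}
Let $L=\Lie(V)$ and let $\omega=\sum[a_i,b_i]\in L$ be the symplectic element. Let $\fr$ be the ideal generated by $\omega$, let $\fp=L/\fr$, and let $U$ be the enveloping algebra of $\fp$. Let $\fh$ be the Lie algebra of positive weight derivations of $L$ that kill $\omega$, and let $\fd$ be the Lie algebra of positive weight derivations of $\fp$. Let $\fL=\Lie(V\oplus\Q y)$, where $y$ has weight $2$ and homological degree $1$, with differential given by $dy=\omega$ and $dV=0$.
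\end{definition}

A \emph{module} is an $\fh$-module with a compatible action of $\Sp=\Sp(V)$. For example, $\fL$ is a complex of modules, with $\fh$ killing $y$. We identify enveloping algebras with symmetric algebras by symmetrization. This identification commutes with derivations. For a complex $M$ of duals of modules, put
$$C(M)=C^*(\fh;M)^{\Sp}.$$

Recall that $\fh$ is spanned by unrooted trivalent trees with at least three leaves labeled by $V$, modulo antisymmetry and the Jacobi relation. Similarly, $L$ is spanned by rooted trees. By invariant theory, an invariant multilinear form in the labels is a unique linear combination of pairings of the leaves. We call the pairs \emph{chords}. So $C((L^*)^{\otimes p})$ is a complex of graphs, made in degree $j$ from $p$ rooted trees and $j$ unrooted trees joined by chords. The differential turns an edge of a tree into a chord, and hence acts separately on the connected components. In particular,
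$$C((L^*)^{\otimes p})=C(\Q)\otimes G(p),$$
where $G(p)$ is spanned by the graphs in which every component contains a root. For the same reason, $H^*(\fh)^{\Sp}$ is a free graded-commutative algebra.

We use two pieces of homological terminology. A complex is \emph{bounded by} a family of complexes if its cohomology vanishes in every degree and weight in which all of theirs does. For example, a complex is bounded by any complex containing it as a retract, and by the associated graded of a filtration that is finite in each weight. Next, let $M$ be a dg module over a commutative dg algebra and let $a$ be a cocycle of that algebra. We write $M\kos a$ for $M\otimes\Sym(\theta)$ with $d\theta=a$. Up to isomorphism, this depends only on the class of $a$. If $a$ is exact, then $M$ is a retract of $M\kos a$.

\subsection{Known results}

Let $\Gamma_{n,s}$ be the group of homotopy classes of self-equivalences of a rank $n$ graph with $s$ fixed legs. So $\Gamma_{n,0}=\Out(F_n)$ and $\Gamma_{n,1}=\Aut(F_n)$. Gluing legs gives \emph{assembly maps} between the homology groups of these groups \cite{CHKV}.

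\begin{theorem}[\cite{Kon,CV,CKV}]\label{kontsevich}
Suppose $2n-2+s>0$. The part of $C((V^*)^{\otimes s})$ spanned by connected graphs of rank $n$ has $j$th cohomology $H_{2n-2+s-j}(\Gamma_{n,s})$.
\end{theorem}

The isomorphism comes from viewing a graph as a cubical chain in the spine of the moduli space of graphs. Hence it takes gluing of legs to assembly.

\begin{theorem}\label{known}
The following hold.
\begin{enumerate}
\item For $d>0$ and $n$ sufficiently large, $H_d(\Aut(F_n))=0$ \cite{Cerf,Gal}.
\item The map $H_d(\Aut(F_n))\to H_d(\Out(F_n))$ is surjective \cite{CHKV}.
\item We have $H_3(\Aut(F_3))=0$ and $H_4(\Aut(F_4))=\Q$ \cite{HVrat}. The Morita class in $H_4(\Out(F_4))$, assembled from two copies of the generator of $H_2(\Gamma_{1,3})$, is non-zero \cite{CVMor,CHKV}.
\item We have $H_2(\Gamma_{1,s})=\Lambda^2H_1((S^1)^{s-1})$ and $H_2(\Gamma_{2,2})=0$. The $\Sigma_5$-representation $H_4(\Gamma_{2,5})$ is the sum of the irreducibles indexed by $(3,2)$ and $(2,2,1)$ \cite{CHKV}.
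\end{enumerate}
\end{theorem}

\begin{proposition}[\cite{Lab,HL,AK}]\label{surface}
The map $\fL\to\fp$ is a quasi-isomorphism, and $\fp$ has trivial center. The Lie algebra $\fr$ is free, and $\fr/[\fr,\fr]$ is the free $U$-module on $\omega$. For a $\fp$-module $N$, the groups $H^*(\fp;N)$ are computed by
$$N\longrightarrow\Der(L,N)\longrightarrow N,$$
where the first map forms inner derivations and the second evaluates at $\omega$. If $N$ is projective, then only $H^2(\fp;N)=N_\fp$ can be non-zero.
\end{proposition}

\begin{proposition}\label{plucker}
Consider $P(E)=\Sym(S^2E)/(S^4E)$ as an algebra in polynomial functors of $E$. Then $P(E)=\Sym(E\otimes Y_0)^{\SL_2}$, where $Y_0$ is the standard representation of $\SL_2$ placed in odd degree. The minimal model of $P(E)$ is $\Sym(\bigoplus_{m\ge1}Z_m)$, where $Z_m$ has homological degree $m-1$ and polynomial degree $2m$. Moreover $Z_1=S^2E$ and $Z_2=S^4E$.
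\end{proposition}

Indeed, such statements can be tested on purely odd spaces $E$. There $P(E)$ is the Pl\"ucker algebra of a Grassmannian of planes, which has a quadratic Gr\"obner basis \cite{Stu} and so is Koszul. The description of the minimal model is a standard consequence of Koszulness \cite{Ber}.

\section{Properties of symplectic derivations}

Here we relate $\fh$ and $\fd$ to $\Aut(F_n)$ and study the kernel of $\fh\to\fd$. We first restate the degree theorem.

\begin{lemma}\label{acyclic}
We have $H^j(G(p))=0$ for $j>0$.
\end{lemma}

\begin{proof}
We have $G(0)=\Q$, and $G(1)$ is a summand of $G(3)$, so assume $p\ge2$. Identifying the roots of a graph of weight $2n$ gives a based graph of rank $n$ and degree $d=2n-p$.

The spine $X$ of $\CV_n$ has a cube for each marked graph $\Gamma$ with a forest $F$. Its faces are obtained by removing an edge from $F$ or by contracting an edge of $F$. The cubes with $\deg\Gamma\le d$ form a deformation retract $X^{\le d}$ of $\CV_n^{\le d}$ of dimension at most $d$. By Theorem \ref{degree}, the complex $C_*(X^{\le d},X^{\le d-1})$ has homology only in degree $d$.

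Contracting an edge at the basepoint lowers the degree, so those faces are absent from the relative complex. It is therefore a direct sum indexed by the sphere systems dual to the edges at the basepoint. In the language of \cite{AM}, such a system is a pillar together with loops at the basepoint. So numbering the $p$ half-edges at the basepoint replaces each summand by $p!$ copies of itself. The numbered complex is again exact below its top degree $d$. It consists of projective $\Q\Aut(F_n)$-modules, so its complex of coinvariants is also exact below degree $d$.

We compare the coinvariants with $G(p)$ as in \cite{CV}. Regard $F$ as containing all vertices, and filter by its number of components, so that only the contractions remain. We obtain tensor products of complexes of trees. There is a rooted tree for each half-edge at the basepoint, and an unrooted tree for each of the $j$ components of $F$ missing the basepoint. Each complex of trees has homology only on trivalent trees, where it is dual to the corresponding space of Lie words. Such a forest has $d-j$ edges. The remaining differential turns an edge of $F$ into a chord. Thus $H^j(G(p))$ in weight $2n$ is the homology of the coinvariants in degree $d-j$.
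\end{proof}

Splitting off the components without roots gives an isomorphism of algebras
$$H^*(\fh\ltimes L)^{\Sp}=H^*(\fh)^{\Sp}\otimes R.$$
The cohomology of $L$ is $\Q$ in degree $0$ and $V^*$ in degree $1$. So by Theorem \ref{kontsevich}, the part of $R$ of degree $T$ and weight $2n$ is
\begin{equation}\label{R}
R^T_{2n}=H_{2n-T}(\Aut(F_n)).
\end{equation}
The Lie algebra $\fh\ltimes L$ maps to $\fd$, with $L$ acting by inner derivations.

\begin{proposition}\label{compare}
The map $H^*(\fd)^{\Sp}\to H^*(\fh\ltimes L)^{\Sp}$ is an isomorphism.
\end{proposition}

\begin{proof}
We first construct a resolution of $\fd$. Freely adjoin to $\fL$ a generator $x$ of degree $-1$ and weight $0$ with $dx=-\frac12[x,x]$, and call the result $\widehat\fL$. The derivation $\delta=d+\ad_x$ squares to zero, and so it kills $\widehat\omega=\delta y=\omega+[x,y]$. Let $\fH$ be the Lie algebra of positive weight derivations $D$ of $\widehat\fL$ with
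$$Dy=0,\qquad D(V\oplus\Q x)\subset\fL,\qquad D\widehat\omega=0.$$
For $D\in\fH$ and $v\in V$ we have $[\delta,D]y=0$ and
\begin{equation}\label{diff}
[\delta,D]v=dDv-(-1)^{|D|}[Dx,v],\qquad [\delta,D]x=dDx.
\end{equation}
So $\fH$ is a dg Lie algebra acting on $(\widehat\fL,\delta)$. Twist the differential of $\fH\ltimes\widehat\fL$ by the Maurer--Cartan element $-x$. Then $\fE=\fH\ltimes\fL$ is a dg subalgebra, with dg ideal $(\fL,d)$. Its degree zero part is $\fh\ltimes L$.

The formulas \eqref{diff} define a differential on all of $\Hom(V\oplus\Q x,\fL)$. The map $D\mapsto D\widehat\omega$ from this complex to $\fL$ is a chain map. On derivations of positive weight, its kernel is $\fH$ and its image is everything of weight greater than $2$. Hence $\fH$ is quasi-isomorphic to the positive weight part of the total complex of $\fL\to\Hom(V,\fL)\to\fL$. By Proposition \ref{surface} we may replace $\fL$ by $\fp$ here, and the homology is $\fd/\fp$ in degree zero. So $\fE\to\fd$ is a quasi-isomorphism.

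Filter $C^*(\fE)$ by internal degree. It remains to show that, for the graded Lie algebra $\fE$ with zero differential, the invariant cohomology is concentrated in internal degree zero. Let $\fn\subset\fH$ consist of the linear derivations. These are given by $v\mapsto\langle a,v\rangle y$ and $x\mapsto\pm a$ for $a\in V$. So $\fn$ is an abelian copy of $V$ in degree $1$, and it acts on $V'=V\oplus\Q y$. The word length $m$ part of $\fH$, for $m\geq 2$, is the kernel of the bracket $V'\otimes\Lie_m(V')\to\Lie_{m+1}(V')$. Hence the $\fn$-module $\fE/\fn$ is a sum of Schur functors of $V'$. By the Hochschild--Serre filtration for the subalgebra $\fn$, it suffices to treat $C^*(\fn;(V'^*)^{\otimes m})^{\Sp}$.

Here $C^*(\fn)$ is the algebra of polynomials in $a\in V$, and $\langle a,a\rangle=0$. So the invariants have a basis in which each of the $m$ factors is either paired with another factor, or equal to $y^*$, or equal to $\langle a,-\rangle$. The differential replaces $y^*$ by $\pm\langle a,-\rangle$. For a fixed partial pairing, we get a tensor product of acyclic two-term complexes, one for each unpaired factor. Only the complete pairings survive, and these have internal degree zero.
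\end{proof}

\begin{definition}
Choose cocycles $q_1,q_2,\ldots\in C^*(\fd)^{\Sp}$ that correspond under Proposition \ref{compare} to free generators of $H^*(\fh)^{\Sp}$. For a dg module $M$ over $C^*(\fd)^{\Sp}$, let $\overline M=M\kos(q_1,q_2,\ldots)$. We abbreviate $\overline{C(M)}$ to $\oC(M)$.
\end{definition}

The functor $\oC$ is exact. By Proposition \ref{compare} and Lemma \ref{acyclic},
\begin{equation}\label{bar}
H^*\Big(\overline{C^*(\fd)^{\Sp}}\Big)=R\qquad\text{and}\qquad H^*\big(\oC((L^*)^{\otimes p})\big)=H^0(G(p)).
\end{equation}

Let $W$ be the quotient module $L/\Q\omega$. The next lemma lets us apply \eqref{bar} to $W$, as long as one factor of $L$ is present.

\begin{lemma}\label{split}
Let $Y$ be a finite-dimensional graded vector space with a homogeneous basis. The inclusion of modules
$$L^*\otimes\Sym(W^*\otimes Y)\subset L^*\otimes\Sym(L^*\otimes Y)$$
has a retraction that is linear over $\Sym(W^*\otimes Y)$ and preserves the polynomial degree in each basis vector of $Y$. In particular, $L\otimes W^{\otimes p}$ is a summand of $L^{\otimes(p+1)}$.
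\end{lemma}

\begin{proof}
We use the symplectic Fox pairing \cite{MT}. Let $I$ be the augmentation ideal of the tensor algebra $UL$. There is a unique bimodule map $\eta\colon I\otimes I\to UL$ with $\eta(v,\omega)=v$ for all $v\in V$. Up to sign, it contracts the last letter of the first word with the first letter of the second. Since $\fh$ and $\Sp$ preserve $\omega$, uniqueness shows that $\eta$ is a map of modules. Composing with the projection $UL=\Sym(L)\to L$ gives a map of modules $r\colon L\otimes L\to L$ with $r(u,\omega)=u$.

For a basis vector $z$ of $Y$, let $\partial_z$ be differentiation along $\omega$ in the variable $z$. Let $t_z$ be the $\Sym(L^*\otimes Y)$-linear operator given by $r^*\colon L^*\to L^*\otimes(L^*\otimes z)$. The graded commutator $[\partial_{z'},t_z]$ is $1$ if $z=z'$ and is $0$ otherwise. So $\sum_k(-t_z)^k\partial_z^k/k!$ is a projection onto $\ker\partial_z$ that commutes with $\partial_{z'}$ for $z'\ne z$. The product of these projections is the required retraction. The last claim follows by taking multilinear parts.
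\end{proof}

Let $\fk$ be the part of $\ker(\fh\to\fd)$ of weight greater than $2$. It is an ideal of $\fh$, and we need two descriptions of it. The absence of odd symmetric powers from the first is essential to our estimate.

\begin{lemma}\label{kernel}
The map $\fh\to\fd$ is surjective, with kernel $\Q\ad_\omega\oplus\fk$.
\begin{enumerate}
\item There is a filtration $\fk=\fk_1\supset\fk_2\supset\cdots$ by submodules and an isomorphism
$$e\colon\fk_1/\fk_2\longrightarrow\bigoplus_{k\ge1}S^{2k}\fp\subset U,$$
lowering weight by $2$, such that $D(z)\equiv z\,e(D)\cdot\omega$ modulo $[\fr,\fr]$ for $D\in\fk$ and $z\in L$. For $s\ge2$, the module $\fk_s/\fk_{s+1}$ is a summand of a sum of modules $\fp^{\otimes p}$ with $p\ge1$, with weights raised by $2s$.
\item The module $\fk$ has a left resolution whose $j$th term is a summand of a sum of modules $L^{\otimes p}$ with $p\ge1$, with weights raised by $2j+2$.
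\end{enumerate}
\end{lemma}

\begin{proof}
For an $L$-module $N$, evaluation at $\omega$ is a map $\Der(L,N)\to N$ that can be identified with the action $V\otimes N\to N$. A lift $D$ to $L$ of an element of $\fd$ has $D\omega\in[V,\fr]$. So it can be corrected by a derivation into $\fr$ to lie in $\fh$. This proves surjectivity. The kernel is $K=\ker(\Der(L,\fr)\to\fr)$.

(1) Let $\gamma_s$ be the lower central series of $\fr$, and let $K_s\subset K$ consist of the derivations into $\gamma_s$. The $\fp$-module $N_s=\gamma_s/\gamma_{s+1}=\Lie_s(U\cdot\omega)$ is projective. By Proposition \ref{surface}, each $D\in K_s$ is congruent modulo $\gamma_{s+1}$ to $[-,t]$ for a unique $t\in N_s$. Such a $t$ occurs exactly when $[\omega,t]\in[V,\gamma_{s+1}]$. As $[V,\gamma_{s+1}]$ contains $\gamma_{s+2}$, we get
$$K_s/K_{s+1}=\ker\big([\omega,-]\colon N_s\to(N_{s+1})_\fp\big).$$
Identify $U^{\otimes s}$ with $(U^{\otimes(s+1)})_\fp$, on which $\Sigma_{s+1}$ acts. The displayed map is obtained by tensoring this $\Sigma_{s+1}$-module with the bracket $\operatorname{Ind}_{\Sigma_s}^{\Sigma_{s+1}}\Lie(s)\to\Lie(s+1)$. So its kernel is a summand of a sum of copies of $U^{\otimes s}$, with weights raised by $2s$. For $s\ge2$, the unit of $U^{\otimes s}$ contributes nothing, because $\Lie_s(\Q\omega)=0$. For $s=1$, the transposition acts on $U$ by the antipode, and the kernel is its fixed space $\bigoplus_{k\ge0}S^{2k}\fp$. The term $k=0$ is spanned by $\ad_\omega$. Now put $\fk_s=\fk\cap K_s$.

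(2) For $k\ge1$, the degree $k$ part of $\fL$ is $\fL_k=\Lie_k(UL\cdot y)$, which is a projective $UL$-module. These modules resolve $\fr$. For projective $N$, the map $\Der(L,N)\to N$ is injective with cokernel $N_L$. Hence $(\fL_{\ge1})_L$ is quasi-isomorphic, as a complex of modules, to $\Der(L,\fr)\to\fr$. The term $(\fL_1)_L=\Q y$ accounts for the cokernel $\Q\omega$. So $(\fL_{\ge2})_L$ resolves $K$ once its weights are lowered by $2$. Its $j$th term is a summand of
$$((UL)^{\otimes(j+2)})_L\cong\Sym(L)^{\otimes(j+1)},$$
with weights raised by $2j+2$. The only part that involves no letter from $V$ is spanned by $[y,y]$, and it corresponds to $\ad_\omega$. Removing it gives the resolution of $\fk$.
\end{proof}

We also need one relation in the algebra $R$.

\begin{lemma}\label{morita}
Every element of $R^4_8=H_4(\Aut(F_4))$ has square zero.
\end{lemma}

\begin{proof}
In $C^*(\fh\ltimes L)$, the differential of an element of $(\Lie_2V)^*$ has two terms. One is the corresponding product of two elements of $V^*$, and the other is a tripod. So in positive weights the product of $R$ is, up to sign, given by gluing the two legs to a tripod.

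We write assembled classes as formulas, with one leg regarded as the output. The generator of $H_0(\Gamma_{0,3})$ is written as a commutative associative product, and the generator of $H_2(\Gamma_{1,3})$ as a skew bracket $\{a,b\}$. A repeated letter $u$ or $v$ stands for two legs glued together, so that $fu\otimes u=u\otimes fu$. All these classes have even degree. By Theorem \ref{known}(3), the space $R^4_8$ is spanned by $\mu_1=\{u,v\}\{u,v\}$. Theorem \ref{known}(4) gives three rules.
\begin{itemize}
\item The bracket is a derivation in each variable. Indeed, $\{a,b\}$ is the torus on which the legs $a$ and $b$ run around a circle, and substituting a product is a diagonal map.
\item We have $2u\{a,u\}=\{a,uu\}=0$, since this class lies in $H_2(\Gamma_{2,2})$.
\item We have $\{a,b\}\{c,f\}-\{a,c\}\{b,f\}+\{a,f\}\{b,c\}=0$, since no non-zero class in $H_4(\Gamma_{2,5})$ is alternating in four legs.
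\end{itemize}

Put $Q(a,b)=\{a,u\}\{b,u\}$. The first two rules give $u\{a,\{b,u\}\}=-Q(a,b)$. Using this, the equality $\{a,\{b,fu\}\}\{c,u\}=\{a,\{b,u\}\}\{c,fu\}$ expands to
$$\{a,f\}Q(b,c)+\{b,f\}Q(a,c)+\{c,f\}Q(a,b)=0.$$
Gluing $a$ to $b$ gives $2\{v,f\}Q(v,c)=-\mu_1\{c,f\}$. On the other hand, applying the third rule to $(v,f,c,u)$ and multiplying by $\{v,u\}$ gives $2\{v,f\}Q(v,c)=\mu_1\{c,f\}$. Hence $\mu_1\{c,f\}=0$, and so $\mu_1^2=0$.
\end{proof}

\section{New vanishing results}

We now prove Theorem \ref{main}. Let $\cW=C^*(\fh;\Sym(\fk^*))$ be the Weil algebra of the ideal $\fk$. Here $\fk^*$ has degree $2$, and the restriction $\fh^*\to\fk^*$ is added to the differential. This is the cochain algebra of the dg Lie algebra $\fk\to\fh$, so it is quasi-isomorphic to $C^*(\fh/\fk)$. Put $A=\overline{\cW^{\Sp}}$.

By Lemma \ref{kernel}, $\fh/\fk$ is a central extension of $\fd$ by a line of weight $2$. By \eqref{R} and \eqref{bar}, its Gysin sequence takes the form
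\begin{equation}\label{gysin}
H_d(\Aut(F_n))\longrightarrow H^{2n-d}(A)_{2n}\longrightarrow H_{d-1}(\Aut(F_{n-1}))\longrightarrow H_{d-1}(\Aut(F_n)).
\end{equation}
The first map is part of an algebra map $R\to H^*(A)$. Our goal is a vanishing line for $H^*(A)$.

We begin with some relations. Let $\pi\colon\fk\to S^2\fp$ be the first component of $e$. It makes $B=\Sym((S^2\fp)^*)$ a subalgebra of $\Sym(\fk^*)$. The projection
\begin{equation}\label{proj}
\fL\longrightarrow V\oplus[V,y]
\end{equation}
is a map of complexes of modules when the target has zero differential and trivial $\fh$-action. This holds because the images of $d$ and of $\fh$ involve at least two letters from $V$.

\begin{definition}
We define two cocycles in $C(B)$ of degree $4$ and weight $8$. Let $\mu$ be the pullback to $S^2\fp$ of the quadratic function $X\mapsto\tr(X^2)$ on $S^2V=\mathfrak{sp}(V)$. By way of \eqref{proj}, the formula $[a,y]\cdot[b,y]\mapsto\langle a,b\rangle$ defines a cocycle in $C((S^2\fL)^*)$. Let $\nu$ be a cohomologous cocycle in the quasi-isomorphic subcomplex $C((S^2\fp)^*)$.
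\end{definition}

\begin{lemma}\label{relations}
The following hold.
\begin{enumerate}
\item The elements $\mu$ and $\nu$ are cocycles of $A$, and $\mu^2$ and $\nu^2$ are exact in $A$.
\item There is an equivariant quadratic map $f\colon\fk\to S^4\fp$ of the form
$$f(D)=\pi(D)^2+\beta\big(\pi(D),\,e(D)-\pi(D)\big),$$
with $\beta$ bilinear, that is exact as a Weil cochain with coefficients in $S^4\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Weil differentials of $\mu$ and $\nu$ have degree $5$ and weight $8$, and they are at least quadratic in $\fk^*$. They vanish because $\fk$ starts in weight $4$. By \eqref{gysin} and Theorem \ref{known}(3), the classes of $\mu$ and $\nu$ come from $R^4_8$. Now apply Lemma \ref{morita}.

(2) The module $L/[\fr,\fr]$ is an extension of $\fp$ by $U\cdot\omega$. An $\Sp$-equivariant linear splitting gives a cocycle $c\colon\fh\to\Hom(\fp,U)$. The Weil differential of $c$ is, up to sign, its restriction to $\fk$. By Lemma \ref{kernel}(1), this restriction is $D\mapsto(z\mapsto z\,e(D))$. Multiply it by the cocycle $\pi$ and apply the maps of $\fh/\fk$-modules
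$$\Hom(\fp,U)\otimes S^2\fp\longrightarrow U\otimes\fp\longrightarrow S^3\fp\otimes\fp\longrightarrow S^4\fp.$$
The result $f$ is exact. It has the stated form because the $S^3\fp$-component of $z\,\pi(D)\in U$ is the commutative product of $z$ and $\pi(D)$.
\end{proof}

Let $\Xi$ be $(S^4\fp)^*$ placed in degree $3$, with weights raised by $4$. Let $\cN_1=\Sym(\fk^*\oplus\Xi)$ be the Koszul complex of $f$, let $\cN_0=\Sym(\Xi)$, and let $\cN$ be the kernel of the projection $\cN_1\to\cN_0$. For a complex $M$ of modules with a compatible action of $B$, put
$$\cC(M)=\oC(M)\kos(\mu^2,\nu^2).$$
For $i\ge1$, let $\Lambda_i$ be $\Lambda^iL^*$ placed in degree $1-i$, with weights lowered by $2i$.

\begin{lemma}\label{reduce}
In positive weights, $A$ is bounded by the complexes $\cC(\Lambda_i\otimes\cN)$ for $i\ge1$.
\end{lemma}

\begin{proof}
Let $J$ be the kernel of $\cW\to C^*(\fh)$. As $\oC(\Q)\simeq\Q$, the complex $\overline{J^{\Sp}}$ computes $H^*(A)$ in positive weights. Adjoin to it the variables $\Xi$ killing $f$ (before taking invariants), and two variables killing $\mu^2$ and $\nu^2$. By Lemma \ref{relations}, subtracting primitives from the new variables removes these terms from the differential. So the enlarged complex contains $\overline{J^{\Sp}}$ as a retract. Filter it by polynomial degree in $\fk^*$, giving the new variables polynomial degrees $2$, $4$ and $2$. The associated graded is $\cC(\cN)$.

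Wedging with $\omega$ gives, for each $m$, an exact sequence of modules
$$0\to\Q\to L\to\Lambda^2L\to\cdots\to\Lambda^mL\to\Lambda^mW\to0.$$
So $\cC(\cN)$ is bounded by the complexes $\cC(\Lambda_i\otimes\cN)$ for $i\le m$ together with $\cC(\Lambda^mW^*\otimes\cN)$. Here $\Lambda^mW^*$ is placed in degree $-m$ with weights lowered by $2m$, so its weights are at least $-m$. We claim that the last complex has no cohomology in a given degree $T$ and weight $w$ once $m$ is large.

Filter away the Koszul differentials. Resolve $\fk$ by Lemma \ref{kernel}(2) and $\fp$ by $\fL$. Every term of $\cN$ contains a factor $\fk^*$. So every resulting term is dual to a summand of a sum of modules $L^{\otimes p}\otimes W^{\otimes m}$ with $p\ge1$. By Lemma \ref{split} and \eqref{bar}, applying $\oC$ to such a term gives cohomology only in the degree of the term. A factor $\fk^*$ contributes degree $2+j$ and weight at least $3+2j$, for some $j\geq 0$. A factor $\Xi$ contributes degree $3+j$ and weight at least $4+2j$. The two remaining variables have degree $7$ and weight $16$. Hence cohomology can occur only if $T+m\le\frac34(w+m)$. This fails for large $m$.
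\end{proof}

For a degree $T$ and a weight $w$, put
$$\phi=60T-29w.$$
This quantity is additive under tensor products.

\begin{lemma}\label{estimate}
For $i\ge1$, the cohomology of $\cC(\Lambda_i\otimes\cN_1)$ is supported where $\phi\le81$. The cohomology of $\cC(\Lambda_i\otimes\cN_0)$ is supported where $\phi\le29$.
\end{lemma}

\begin{proof}
We treat $\cN_1$ in four steps and then return to $\cN_0$.

\emph{Step 1: imposing the Pl\"ucker relations.}
Give $\fk^*$ the increasing filtration whose first term is $\bigoplus_{k\ge2}(S^{2k}\fp)^*$ and whose $s$th term is $(\fk/\fk_s)^*$ for $s\ge2$. Put $\Xi$ in filtration $4$, and put the variables killing $\mu^2$ and $\nu^2$ in filtrations $8$ and $4$. The term $\beta$ of $f$ has filtration $3$, so it disappears from the associated graded. There $\cN_1$ becomes the tensor product of $\Sym(Z_1\oplus Z_2)$ with the symmetric algebra on the remaining graded pieces of $\fk^*$. Here we use the notation of Proposition \ref{plucker} with $E=\fp^*$.

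By the Poincar\'e lemma, $\Sym(Z_1\oplus Z_2)$ is quasi-isomorphic to the de Rham complex of the minimal model of $P(E)$ relative to $\Sym(Z_1\oplus Z_2)$. Filter this by form degree, and then by the polynomial degree of the differentials $dZ_m$. The associated graded is quasi-isomorphic to $P(E)\otimes\Sym(\bigoplus_{m\ge3}dZ_m)$. These operations are all $B$-linear and natural in $E$. In our grading, $Z_m$ has degree $2m-(m-1)$, so $dZ_m$ has degree $m+2$. Finally, write $P(E)=\Sym(E\otimes Y_0)^{\SL_2}$, with $Y_0$ in degree $1$ and weight $1$.

We may thus replace $\cN_1$ by the $\SL_2$-invariants of the symmetric algebra on the following \emph{blocks}. Each block is a shifted summand of a sum of tensor powers of $\fp^*$, and we may enlarge it to that sum. We call the tensor factors its \emph{slots}.
$$\begin{array}{l|c|c|c|c}
\text{block}&\text{slots}&\text{degree}&\text{weight shift}&\phi\text{ of the shift}\\ \hline
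\fp^*\otimes Y_0\ (\text{a \emph{hair}})&1&1&1&31\\
(S^{2k}\fp)^*,\ k\ge2&\ge4&2&2&62\\
(\fk_s/\fk_{s+1})^*,\ s\ge2&\ge1&2&2s&\le4\\
dZ_m,\ m\ge3&2m&m+2&2m&120+2m
\end{array}$$
The cocycles $\mu$ and $\nu$ involve only hairs.

\emph{Step 2: resolving the slots.}
Replace $\fp$ by $\fL$ in every slot. After changing $\nu$ by a coboundary, both $\mu$ and $\nu$ are pulled back along \eqref{proj}. Write $\fL=L\ltimes\Lie(UL\cdot y)$, and use the Poincar\'e--Birkhoff--Witt filtration in which $y$ and the elements of $L$ have length one. The associated graded is the free product of $\Lie(y)$ with the abelian Lie algebra on the module $L$, with $dy=\omega$. Filter once more using $\Q\omega\subset L$. The result is
$$W\ltimes\Lie\big(\Q\omega\oplus\Sym(W)\cdot y\big),$$
where $W$ is abelian and $d$ kills all the displayed generators except $y$. This maps quasi-isomorphically onto
$$\cH=W\oplus\Lie\big(\Sym^{>0}(W)\cdot y\big).$$
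The projection \eqref{proj} is compatible with both filtrations and factors through $\cH$. So we may replace $\fL$ by $\cH$.

The functions $\mu$ and $\nu$ involve only hairs lying in $W\oplus[W,y]$. Apply Lemma \ref{split} with one factor $L^*$ taken from $\Lambda_i$. We use four variables for the hairs just mentioned, and one variable of polynomial degree one for every other factor $W^*$. After projecting to $\SL_2$-invariants, we obtain a retraction that commutes with $\mu$ and $\nu$. So we may replace $W$ by $L$ in the formula for $\cH$.

By \eqref{bar}, the cohomology of $\oC$ is now the space of cocycles in a span of graphs built from rooted trees and chords. We call the leaves of these trees \emph{letters}. A letter has $\phi=-29$, and an occurrence of $y$ has $\phi=2$. By the formula for $\cH$, every slot contains at least one letter, and it contains no more occurrences of $y$ than letters.

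\emph{Step 3: killing $\mu^2$ and $\nu^2$.}
Call a hair \emph{thin} if it has exactly one letter. The thin hairs are the coordinates of two odd vectors $z_1,z_2$ in $V$ and of two even vectors $z'_1,z'_2$, the latter coming from $[V,y]$. The space of cocycles is a tensor product over connected components. So before taking $\SL_2$-invariants it has the form $\mathcal S\otimes\mathcal M$. Here no graph occurring in $\mathcal M$ has a chord joining two thin hairs, and $\mathcal S$ is the free graded-commutative algebra on such chords. The generators of $\mathcal S$ are:
\begin{itemize}
\item three even elements $g_{ab}=\langle z_a,z_b\rangle=g_{ba}$, with $\phi=4$;
\item four odd elements $\langle z_a,z'_b\rangle$, with $\phi=6$;
\item one even element $\langle z'_1,z'_2\rangle$, with $\phi=8$.
\end{itemize}
Up to non-zero scalars, $\nu$ is the last generator and $\mu$ is $\det(g_{ab})$. For the second assertion, note that $\mu$ is non-zero in $P(V^*)$ because $S^4V$ has no $\Sp$-invariants. So $\mu^2,\nu^2$ is a regular sequence, and our complex is bounded by
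$$\big(\mathcal S/(\mu^2,\nu^2)\otimes\mathcal M\big)^{\SL_2}.$$

Consider the part of $\mathcal M$ with $h$ hairs. Its highest $\SL_2$-weights are at most $h$. Those of the exterior algebra on the odd generators are at most $2$. The highest weights in the polynomial degree $k$ part of $\Q[g_{ab}]/(\mu^2)$ are at least $2k-4$. So invariants occur only if $2k-4\le h+2$. The factor from $\mathcal S$ therefore contributes at most $4k+24+8\le2h+44$ to $\phi$.

\emph{Step 4: counting.}
Fix a graph occurring in $\mathcal M$. Distribute the term $2h$ by adding $2$ to each hair, so that the shift of a hair now counts $33$. A thin hair then contributes at most $33-29+2=6$. Its chord ends at a letter outside the thin hairs, and we charge its contribution to that letter. We also charge each remaining $y$ to a different letter in its own slot. Each letter outside the thin hairs now contributes at most $-29+6+2=-21$. So the remaining blocks, in the order of the table, contribute at most
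$$33-2\cdot21,\qquad62-4\cdot21,\qquad4-21,\qquad120+2m-2m\cdot21.$$
None of these is positive, since $m\ge3$. The factor $\Lambda_i$ has a shift with $\phi=60-2i$ and at least $i$ letters, so it contributes at most $37$. In total, $\phi\le44+37=81$.

For $\cN_0$, Step 2 applies again, and there are no hairs. Each factor $\Xi$ contributes at most $64+4(-29+2)<0$. The variables killing $\mu^2$ and $\nu^2$ have $\phi=-44$. The factor $\Lambda_i$ contributes at most $60-2i-29i\le29$.
\end{proof}

\begin{theorem}\label{line}
If $60T-29w>89$, then $H^T(A)_w=0$.
\end{theorem}

\begin{proof}
In weight zero, $A$ is $\Q$ in degree zero. For positive weights, use the long exact sequence of $0\to\cN\to\cN_1\to\cN_0\to0$. Its connecting map raises $\phi$ by $60$. So by Lemma \ref{estimate}, the cohomology of each $\cC(\Lambda_i\otimes\cN)$ is supported where $\phi\le\max(81,29+60)=89$. Lemma \ref{reduce} completes the proof.
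\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $0<d\le\frac{31}{30}n-\frac32$, and let $n'\ge n$. For $w=2n'+2$ and $T=w-(d+1)$, we have
$$60T-29w=62n'-60d+2\ge92.$$
By Theorem \ref{line} and \eqref{gysin}, the group $H_d(\Aut(F_{n'}))$ injects into $H_d(\Aut(F_{n'+1}))$. This holds for every $n'\ge n$, so $H_d(\Aut(F_n))=0$ by Theorem \ref{known}(1). The statement for $\Out(F_n)$ follows from Theorem \ref{known}(2).
\end{proof}

\begin{thebibliography}{GKRW19}

\bibitem[AK87]{AK} M. Asada and M. Kaneko, \emph{On the automorphism group of some pro-$l$ fundamental groups}, Adv. Stud. Pure Math. \textbf{12} (1987).

\bibitem[AM22]{AM} J. Aygun and J. Miller, \emph{A degree theorem for the simplicial closure of Auter Space}, arXiv:2208.12358.

\bibitem[Ber14]{Ber} A. Berglund, \emph{Koszul spaces}, Trans. Amer. Math. Soc. \textbf{366} (2014).

\bibitem[BM20]{BM} A. Berglund and I. Madsen, \emph{Rational homotopy theory of automorphisms of manifolds}, Acta Math. \textbf{224} (2020).

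\bibitem[BV05]{BV} M. Bridson and K. Vogtmann, \emph{Automorphism groups of free groups, surface groups and free abelian groups}, arXiv:math/0507612.

\bibitem[CHKV16]{CHKV} J. Conant, A. Hatcher, M. Kassabov, and K. Vogtmann, \emph{Assembling homology classes in automorphism groups of free groups}, Comment. Math. Helv. \textbf{91} (2016).

\bibitem[CKV15]{CKV} J. Conant, M. Kassabov, and K. Vogtmann, \emph{Higher hairy graph homology}, Geom. Dedicata \textbf{176} (2015).

\bibitem[CV03]{CV} J. Conant and K. Vogtmann, \emph{On a theorem of Kontsevich}, Algebr. Geom. Topol. \textbf{3} (2003).

\bibitem[CV04]{CVMor} J. Conant and K. Vogtmann, \emph{Morita classes in the homology of automorphism groups of free groups}, Geom. Topol. \textbf{8} (2004).

\bibitem[CuV86]{CulV} M. Culler and K. Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. \textbf{84} (1986).

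\bibitem[FNW23]{FNW} M. Felder, F. Naef, and T. Willwacher, \emph{Stable cohomology of graph complexes}, Selecta Math. \textbf{29} (2023).

\bibitem[Gal11]{Gal} S. Galatius, \emph{Stable homology of automorphism groups of free groups}, Ann. of Math. \textbf{173} (2011).

\bibitem[GKRW19]{GKRW} S. Galatius, A. Kupers, and O. Randal-Williams, \emph{$E_2$-cells and mapping class groups}, Publ. Math. IH\'ES \textbf{130} (2019).

\bibitem[GVW26]{GVW} M. Grego, T. V\'itek, and T. Willwacher, \emph{The homology of $\Out(F_8)$ and $\Aut(F_7)$}, arXiv:2609.30872.

\bibitem[HL87]{HL} S. Halperin and J.-M. Lemaire, \emph{Suites inertes dans les alg\`ebres de Lie gradu\'ees}, Math. Scand. \textbf{61} (1987).

\bibitem[HV98a]{Cerf} A. Hatcher and K. Vogtmann, \emph{Cerf theory for graphs}, J. London Math. Soc. \textbf{58} (1998).

\bibitem[HV98b]{HVrat} A. Hatcher and K. Vogtmann, \emph{Rational homology of $\Aut(F_n)$}, Math. Res. Lett. \textbf{5} (1998).

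\bibitem[Kon93]{Kon} M. Kontsevich, \emph{Formal (non)commutative symplectic geometry}, The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993.

\bibitem[KMP]{KMP} A. Kupers, J. Miller, and P. Patzt, work on the non-vanishing of the Morita classes and their determinant-twisted analogues, as reported in \cite[Section 1]{GVW}.

\bibitem[Lab70]{Lab} J. Labute, \emph{On the descending central series of groups with a single defining relation}, J. Algebra \textbf{14} (1970).

\bibitem[MT13]{MT} G. Massuyeau and V. Turaev, \emph{Fox pairings and generalized Dehn twists}, Ann. Inst. Fourier \textbf{63} (2013).

\bibitem[Stu93]{Stu} B. Sturmfels, \emph{Algorithms in invariant theory}, Springer, 1993.

\bibitem[Wan26]{Wang} K. Wang, \emph{Periodic families in the homology of $GL_n(\mathbb F_2)$}, arXiv:2601.12431.

\end{thebibliography}

\end{document}
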